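\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\SYS}{\mathrm{SYS}}
\DeclareMathOperator{\crk}{crk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Modular Circuits and Conjunctions\\ of Quadratic Congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that $\MOD_p\circ\MOD_m\circ\AND_2$-circuits need exponential size to compute a certain conjunction of $n$ quadratic congruences modulo a prime $q\neq p$, although one random quadratic congruence computes it with one-sided error $1/q$. For $q=2$ the underlying bound is sharp: in every characteristic other than $2$, the expansion into $2^n$ quadratic phases is optimal up to a factor $2^{\varepsilon n}$. The proof relies on a recent theorem on the asymptotic spectrum of tensors.

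We derive exponential lower bounds for a class of nilpotent algebras and for extensions of $p$-groups by nilpotent groups of class two. We also show that over the complex numbers no linear rank method can prove that a function needs more than three quadratic phases. The Constant Degree Hypothesis, which concerns conjunctions of variables, remains open.
\end{abstract}

\section{Introduction}

It is not known whether counting modulo a fixed integer can simulate conjunction efficiently. Barrington, Straubing and Th\'erien~\cite{BST} conjectured that bounded depth circuits made of $\MOD_m$-gates, the $\CC[m]$-circuits, need size $2^{n^{\Omega(1)}}$ to compute the $n$-ary $\AND$. Kompatscher~\cite{Kom} showed that this is equivalent to a statement about absorbing polynomials of finite nilpotent algebras, and that it would give quasipolynomial algorithms for solving equations in these algebras. The general lower bounds are barely superlinear~\cite{CGPT}.

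One difficulty is that conjunctions are easy for probabilistic circuits~\cite{HK}. A random linear combination of congruences modulo a prime $q$ holds if all of them hold, and otherwise it holds with probability $1/q$. A lower bound therefore has to exploit that the circuit is correct on every input.

This can be done for two layers of gates. Let $p$ be a prime. A $\MOD_p\circ\MOD_m\circ\AND_d$-circuit has a $\MOD_p$-gate at the output, a layer of $\MOD_m$-gates below it, and $\AND$-gates of fan-in at most $d$ next to the inputs. The following statement is a theorem for $d=1$~\cite{BST,GT}.

\begin{conj}[Constant Degree Hypothesis~\cite{BST}]\label{conj:CDH}
For fixed $p$, $m$ and $d$, every $\MOD_p\circ\MOD_m\circ\AND_d$-circuit that computes the $n$-ary $\AND$ has size $2^{\Omega(n)}$.
\end{conj}

For $d\geq 2$, superpolynomial bounds are known under restrictions on the bottom gates~\cite{GT,Gro} or under symmetry assumptions~\cite{KW}. The case $d=2$ has an analogue over $\C$, which asks how many \emph{quadratic phases} $(-1)^{Q}$, with $Q$ a quadratic polynomial over $\Z_2$, are needed to write $\AND$ as a linear combination. Sinha and Lovitz~\cite{SL} proved the bound $\Omega(n^2/\log n)$.

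The theorem for $d=1$ implies that these circuits cannot efficiently compute conjunctions of their own middle gates. In this paper we prove that statement for $d=2$. For a prime $q$ and integers $\ell,n$, let $\SYS_{q,\ell,n}$ be the function that tests the system
\begin{equation}\label{eq:system}
\langle x_j,z_j\rangle\equiv y_j \pmod q\qquad (j=1,\dots,n),
\end{equation}
where $x_j,z_j\in\Z_q^\ell$ and $y_j\in\Z_q$. We encode each element of $\Z_q$ as a sum of $q-1$ bits. For fixed $q$ and $\ell$ there are then $O(n)$ input bits, and each congruence is tested by one $\MOD_q\circ\AND_2$-circuit of constant size.

\begin{thm}\label{thm:intro}
For every prime $q$ and every $\varepsilon>0$ there is an $\ell$ such that the following hold.
\begin{enumerate}
\item For all primes $p\neq q$ and all $m$, every $\MOD_p\circ\MOD_m\circ\AND_2$-circuit computing $\SYS_{q,\ell,n}$ has $2^{\Omega(n)}$ gates in its middle layer.
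\item Let $K$ be a field of characteristic different from $q$. If $\SYS_{q,\ell,n}=\sum_{i=1}^s\lambda_i\zeta_i^{Q_i}$ with $\lambda_i\in K$, $\zeta_i\in K^\times$ and integer polynomials $Q_i$ of degree at most two, then
\[
s\geq\Big(\frac q{q-1}\Big)^{(1-\varepsilon)n}.
\]
\end{enumerate}
\end{thm}

For $q=2$, expanding $\prod_j\frac12\big(1+(-1)^{\langle x_j,z_j\rangle+y_j}\big)$ gives $2^n$ terms, so the base $2$ in (2) is optimal. In contrast, $2^{\lceil n/2\rceil}$ quadratic phases suffice for the $\AND$ of $n$ variables.

Theorem~\ref{thm:intro} falls short of Conjecture~\ref{conj:CDH}, even for $d=2$. For $q=m=2$, substituting the congruences~\eqref{eq:system} into a circuit for $\AND$ doubles its bottom fan-in. So the case $d=m=2$ of the conjecture would follow from part (1) with $\AND_4$ in place of $\AND_2$. We do not prove this.

Our proof uses the Euclidean points of the asymptotic spectrum of tensors constructed in a preprint of OpenAI~\cite{OAI}, and their values on character tables, computed in a companion preprint. We state what we need as Theorem~\ref{thm:flat} and do not reprove it. All our lower bounds depend on it. Tomar~\cite{Tom} reviews these results, lists the main one as a hypothesis, and applies them to linear circuits and threshold circuits.

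The closest earlier results are the exponential lower bounds on the exact and approximate stabilizer rank of magic states, due to Liu and Zhou~\cite{LZ} and Labib~\cite{Lab}. They use the same spectral points over $\C$. Our step of subtracting a tensor of small value is in the spirit of~\cite{Lab}. Theorem~\ref{thm:intro} covers positive characteristic and all moduli, applies to a conjunction, and has the optimal exponent for $q=2$. Graphs of functions, such as~\eqref{eq:system}, are also the standard examples for separating randomized from nondeterministic multiparty communication~\cite{BDPW,KLM}. Those lower bounds concern coverings, whereas the terms of our sums may cancel.

Our second result is unconditional. It shows that over $\C$ the usual rank arguments cannot prove Theorem~\ref{thm:intro}(2), or any growing lower bound for $\AND$.

\begin{thm}\label{thm:barrier}
Let $\omega\in\C$ be a primitive $m$-th root of unity, $m\geq2$. Let $\Lambda$ be a linear map from the functions $\{0,1\}^n\to\C$ to a space of complex matrices. If $\rank\Lambda(\omega^Q)\leq r$ for all polynomials $Q$ over $\Z_m$ of degree at most two, then $\rank\Lambda(f)\leq3r$ for every function $f$.
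\end{thm}

For degree one the situation is different. The matrix $(f(u\oplus v))_{u,v}$ has rank $1$ if $f=(-1)^Q$ with $Q$ linear, and rank $2^n$ if $f=\AND$. Polynomial barriers for rank methods in other settings were proved in~\cite{EGOW}.

Section~\ref{sect:background} introduces the rank we work with and the results on tensors. Section~\ref{sect:main} contains the proofs of Theorems~\ref{thm:intro} and~\ref{thm:barrier}. Section~\ref{sect:algebras} treats nilpotent algebras and groups.

\section{Background on ranks and tensors}\label{sect:background}

\subsection{Cylinder rank}

Let $K$ be a field and let $X,Z,Y$ be finite sets. We write $[\,\cdot\,]$ for the truth value $0$ or $1$ of a statement.

\begin{defi}
The \emph{cylinder rank} $\crk(F)$ of $F\colon X\times Z\times Y\to K$ is the least $s$ such that
\[
F(x,z,y)=\sum_{i=1}^s a_i(x,z)\,b_i(x,y)\,c_i(z,y)
\]
for some $K$-valued functions $a_i,b_i,c_i$. A map on $X\times Z\times Y$, with values in any set, is \emph{$k$-simple} if it is a function of three maps $u_1(x,z)$, $u_2(x,y)$, $u_3(z,y)$ that take at most $k$ values each.
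\end{defi}

Cylinder rank is subadditive under sums and submultiplicative under pointwise products. A $K$-valued $k$-simple function has cylinder rank at most $k^3$, as one sees by summing over the values of $(u_1,u_2,u_3)$. The next lemma is a form of the standard fact that computations in $p$-groups have bounded degree in characteristic $p$ (see~\cite{BST}).

\begin{lem}\label{lem:pgroup}
Let $K$ have characteristic $p$, let $P$ be a finite $p$-group and let $\varphi\colon P\to K$. If $g_1,\dots,g_S\colon X\times Z\times Y\to P$ are $k$-simple, then
\[
\crk\big(\varphi(g_1\cdots g_S)\big)\leq(k^3S+1)^{|P|}.
\]
\end{lem}

\begin{proof}
Extend $\varphi$ linearly to the group algebra $K[P]$. Its augmentation ideal is nilpotent of dimension $|P|-1$, so every product of $|P|$ of its elements vanishes. Writing $g_i=1+(g_i-1)$, we obtain
\[
\varphi(g_1\cdots g_S)=\sum_{j<|P|}\ \sum_{i_1<\dots<i_j}\varphi\big((g_{i_1}-1)\cdots(g_{i_j}-1)\big).
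\]
For each $j$ there are at most $S^j$ summands, and each is $k^j$-simple. So the cylinder rank is at most $\sum_{j<|P|}(k^3S)^j$.
\end{proof}

\subsection{Tensors placed on a rectangle}

Fix an integer $L\geq1$ and put $\Delta=\sqrt{L^2+1}$. We consider the corners and the centre of a rectangle with diagonal $\Delta$:
\[
A=(0,0),\quad A'=(L,0),\quad B=(0,1),\quad B'=(L,1),\quad C=(L/2,1/2).
\]
We call these five points \emph{sites}. By a \emph{tensor} we mean an element of a tensor product of five finite-dimensional $K$-vector spaces, one for each site. Direct sums $S\oplus T$ and Kronecker products $S\otimes T$ are formed site by site. We write $S\leq T$ if $S$ is obtained from $T$ by applying a linear map at each site.

For a set $W$ of sites, $\langle N\rangle_W$ denotes the tensor $\sum_{i=1}^N\bigotimes_{w\in W}e_i$, with one-dimensional spaces at the other sites. It describes a label with $N$ values that is shared by the sites in $W$. For a matrix $M$ we define
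\[
T(M)=\sum_{x,z}M(x,z)\;e_x\otimes e_x\otimes e_z\otimes e_z .
\]
The four factors are placed at $A,A',B,B'$ in this order, and the space at $C$ is one-dimensional.

The following is a special case of the theorem of~\cite{OAI} on Euclidean spectral points, together with the value of character tables from its companion preprint. We put it in our own notation; see \cite[Section~2.2, Theorems~2.4 and~2.5]{Tom} for the general statements.

\begin{thm}\label{thm:flat}
Let $K$ be algebraically closed. There is a function $\Phi$ from tensors over $K$ to the nonnegative reals with the following properties.
\begin{enumerate}
\item If $S\leq T$, then $\Phi(S)\leq\Phi(T)$.
\item $\Phi(S\oplus T)=\Phi(S)+\Phi(T)$ and $\Phi(S\otimes T)=\Phi(S)\Phi(T)$.
\item For two sites $v,w$ at Euclidean distance $\delta$, we have $\Phi(\langle N\rangle_{v,w})=N^{\delta/(L+1)}$.
\item If $H$ is the character table of an Abelian group whose order $N$ is invertible in $K$, then $\Phi(T(H))=N^{(L+\Delta)/(L+1)}$.
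\end{enumerate}
\end{thm}

We note two consequences. First, $\lambda S+\mu T\leq S\oplus T$ for tensors $S,T$ in the same space and all scalars $\lambda,\mu$. Hence
\begin{equation}\label{eq:subadd}
\Phi(\lambda S+\mu T)\leq\Phi(S)+\Phi(T).
\end{equation}
Second, let the sites $u,v,w$ form a triangle of perimeter $\pi$. The product $\langle N\rangle_{u,v}\otimes\langle N\rangle_{v,w}\otimes\langle N\rangle_{w,u}$ is the tensor of $N\times N$ matrix multiplication. By Strassen~\cite{Str}, its $k$-th Kronecker power restricts to $\langle N^{2k-o(k)}\rangle_{u,v,w}$. Applying $\Phi$ and letting $k\to\infty$ gives
\begin{equation}\label{eq:triangle}
\Phi(\langle N\rangle_{u,v,w})\leq N^{\pi/(2(L+1))}.
\end{equation}

\section{Lower bounds for conjunctions of quadratic congruences}\label{sect:main}

In Sections~\ref{sect:levels} and~\ref{sect:result}, $q$ is a prime and $K$ is a field of characteristic different from $q$. Extending $K$ does not increase cylinder rank, so we assume that $K$ is algebraically closed. We put
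\[
\gamma=\frac q{q-1},\qquad G=\Z_q^\ell,\qquad N=q^\ell .
\]

The plan is as follows. A tensor in which all five sites share the inner product $\langle x,z\rangle$ has a large value under $\Phi$. A short representation of~\eqref{eq:system} would produce this tensor from labels shared only along the two short sides of the rectangle. When $L$ is large, such labels contribute too little to $\Phi$.

\subsection{Level sets of the inner product}\label{sect:levels}

For $y\in\Z_q$ let $D_y$ be the $G\times G$ matrix with entries $[\langle x,z\rangle=y]$, and put
\[
S=\bigoplus_{y\in\Z_q}T(D_y).
\]
Let $\omega\in K$ be a primitive $q$-th root of unity. Then $H=(\omega^{\langle x,z\rangle})_{x,z}$ is the character table of $G$.

\begin{lem}\label{lem:levels}
With $\rho=N^{-(\Delta-L)/(L+1)}$ we have $\Phi(S)\geq\gamma\,(1-\rho)\,\Phi(T(H))$.
\end{lem}

\begin{proof}
Let $J$ be the all-ones matrix. Then $T(J)=\langle N\rangle_{A,A'}\otimes\langle N\rangle_{B,B'}$, and Theorem~\ref{thm:flat} gives
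\[
\Phi(T(J))=N^{2L/(L+1)}=\rho\,\Phi(T(H)).
\]
Since $H=\sum_y\omega^yD_y$ and $J=\sum_yD_y$, for every $c\in\Z_q$ we have
\[
H=\omega^cJ+\sum_{y\neq c}(\omega^y-\omega^c)D_y .
\]
The map $M\mapsto T(M)$ is linear, so~\eqref{eq:subadd} yields
\[
(1-\rho)\,\Phi(T(H))\leq\sum_{y\neq c}\Phi(T(D_y)).
\]
We add these inequalities over the $q$ values of $c$. On the right each $y$ occurs $q-1$ times, so by additivity the sum is $(q-1)\Phi(S)$.
\end{proof}

\subsection{The main result}\label{sect:result}

From now on $X=Z=G^n$ and $Y=\Z_q^n$. We write
\[
h(x,z)=(\langle x_1,z_1\rangle,\dots,\langle x_n,z_n\rangle),
\]
so the solutions of~\eqref{eq:system} are the triples with $y=h(x,z)$.

\begin{prop}\label{prop:upper}
Let $F\colon X\times Z\times Y\to K$ be nonzero exactly on the solutions of~\eqref{eq:system}, and let $s=\crk(F)$. Then
\[
\Phi(S)^n\leq\Phi(T(H))^n\cdot q^{2n/(L+1)}\cdot s^{(1+\Delta)/(L+1)}.
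\]
\end{prop}

\begin{proof}
Write $F=\sum_{i=1}^sa_i(x,z)b_i(x,y)c_i(z,y)$. Let $R$ be the Kronecker product of the six tensors in the following table. The last column bounds the value of each, by Theorem~\ref{thm:flat}(3) and~\eqref{eq:triangle}.
\[
\begin{array}{lll}
\text{label}&\text{tensor}&\text{upper bound on }\Phi\\[2pt]
x\in X&\langle N^n\rangle_{A,A',C}&N^{n(L+\Delta)/(2(L+1))}\\
z\in Z&\langle N^n\rangle_{B,B',C}&N^{n(L+\Delta)/(2(L+1))}\\
y\in Y&\langle q^n\rangle_{A,B}&q^{n/(L+1)}\\
y'\in Y&\langle q^n\rangle_{A',B'}&q^{n/(L+1)}\\
i\in\{1,\dots,s\}&\langle s\rangle_{A,B,C}&s^{(1+\Delta)/(2(L+1))}\\
i'\in\{1,\dots,s\}&\langle s\rangle_{A',B',C}&s^{(1+\Delta)/(2(L+1))}
\end{array}
\]
By Theorem~\ref{thm:flat}(4), the first two bounds multiply to $\Phi(T(H))^n$. So $\Phi(R)$ is at most the right-hand side of the claim, and it suffices to prove $S^{\otimes n}\leq R$.

At each site, the basis vectors of $R$ are indexed by the labels shared by that site. We apply the following linear maps:
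\begin{align*}
A&\colon\ e_{x,y,i}\mapsto b_i(x,y)\,e_{x,y}, &
A'&\colon\ e_{x,y',i'}\mapsto b_{i'}(x,y')\,e_{x,y'},\\
B&\colon\ e_{z,y,i}\mapsto c_i(z,y)\,e_{z,y}, &
B'&\colon\ e_{z,y',i'}\mapsto c_{i'}(z,y')\,e_{z,y'},
\end{align*}
\[
C\colon\ e_{x,z,i,i'}\mapsto\frac{a_i(x,z)\,a_{i'}(x,z)}{F(x,z,h(x,z))^2}\;e_{h(x,z)}.
\]
After summation over $i$ and $i'$, the image of $R$ is
\[
\sum_{x,z,y,y'}\frac{F(x,z,y)\,F(x,z,y')}{F(x,z,h(x,z))^2}\;
e_{x,y}\otimes e_{x,y'}\otimes e_{z,y}\otimes e_{z,y'}\otimes e_{h(x,z)}.
\]
The coefficient is $1$ if $y=y'=h(x,z)$, and $0$ otherwise. Thus all five sites carry the same $y$, and the image is
\[
\bigoplus_{y\in Y}T(D_{y_1})\otimes\dots\otimes T(D_{y_n})=S^{\otimes n}.\qedhere
\]
\end{proof}

The main result compares the two bounds on $\Phi(S)$.

\begin{thm}\label{thm:main}
For every prime $q$ and every $\varepsilon>0$ there is an $\ell$ such that the following hold for all $n\geq1$ and all fields $K$ of characteristic different from $q$. Let $F\colon X\times Z\times Y\to K$ be nonzero on all solutions of~\eqref{eq:system}.
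\begin{enumerate}
\item If $F$ vanishes everywhere else, then $\crk(F)\geq\gamma^{(1-\varepsilon)n}$.
\item If for every $(x,z)$ there are at most $t$ values $y$ with $F(x,z,y)\neq0$, then
\[
\crk(F)\geq\frac{\gamma^{(1-\varepsilon)n}}{6tn\ln N+1}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $\varepsilon<1$. First choose $L$ such that
\[
q^{-2/(L+1)}\geq\gamma^{-\varepsilon/3}\qquad\text{and}\qquad\frac{L+1}{L+2}\geq1-\frac\varepsilon3 .
\]
Since $\Delta>L$, the number $\rho$ of Lemma~\ref{lem:levels} tends to $0$ as $\ell$ grows. Choose $\ell$ such that $1-\rho\geq\gamma^{-\varepsilon/3}$. Neither choice depends on $n$ or $K$.

For (1), let $s=\crk(F)\geq1$. Lemma~\ref{lem:levels}, Proposition~\ref{prop:upper} and $1+\Delta\leq L+2$ give
\[
s^{(L+2)/(L+1)}\geq\big(\gamma\,(1-\rho)\,q^{-2/(L+1)}\big)^n\geq\gamma^{(1-2\varepsilon/3)n}.
\]
Hence $s\geq\gamma^{(1-2\varepsilon/3)(1-\varepsilon/3)n}\geq\gamma^{(1-\varepsilon)n}$.

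For (2) we may assume $t\geq2$, since the case $t=1$ is covered by (1). Say that $W\subseteq Y$ \emph{isolates} $(x,z)$ if
\[
\{y\in W:F(x,z,y)\neq0\}=\{h(x,z)\}.
\]
Put each element of $Y$ into $W$ independently with probability $1/t$. A given pair is then isolated with probability at least $\frac1t(1-\frac1t)^{t-1}\geq\frac1{3t}$. There are $N^{2n}$ pairs. By the union bound there are sets $W_1,\dots,W_k$ with $k=\lfloor6tn\ln N\rfloor+1$ such that each pair $(x,z)$ is isolated by some $W_{j(x,z)}$. The function
\[
\sum_{j=1}^k[j(x,z)=j]\,[y\in W_j]\,F(x,z,y)
\]
has cylinder rank at most $k\crk(F)$ and satisfies the hypothesis of (1).
\end{proof}

For $q=2$, the trade-off in (2) is optimal up to a factor $O(n2^{\varepsilon n})$. Testing only $n-k$ of the congruences takes $2^{n-k}$ quadratic phases and gives $t=2^k$.

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
We may assume $\varepsilon<1$, and we take $\ell$ from Theorem~\ref{thm:main}. Fix one encoding for each element of $\Z_q$. Every input bit is then a function of one of $x$, $z$, $y$. Hence every integer polynomial $Q$ of degree at most two in the input bits can be written as
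\[
Q=Q_1(x,z)+Q_2(x,y)+Q_3(z,y).
\]
So $\zeta^Q$ has cylinder rank one, and (2) follows from Theorem~\ref{thm:main}(1).

The same decomposition shows that the output of each $\MOD_m\circ\AND_2$-circuit is $m$-simple. Suppose a circuit as in (1) has $k$ middle gates. Apply Lemma~\ref{lem:pgroup} with $P=\Z_p$, where $g_i$ is the output of the $i$-th middle gate times its number of wires to the output gate. Over $\mathbb F_p$ we obtain
\[
(m^3k+1)^p\geq\crk(\SYS_{q,\ell,n})\geq\gamma^{(1-\varepsilon)n}.\qedhere
\]
\end{proof}

A symmetric gate of fan-in $k$ over $\AND_2$-gates is $(k+1)$-simple. So the same proof gives an exponential bound on the number of wires if the middle gates are arbitrary symmetric gates. Such circuits compute $\AND$ easily. A proof of Conjecture~\ref{conj:CDH} must therefore use more about $\MOD_m$-gates than we do.

\subsection{A limit on rank methods}

The proof of Theorem~\ref{thm:barrier} combines two known ideas. One is the scaling of tuples of matrices~\cite{KN,Gur}, which was applied to rank bounds in~\cite{DGOS}. The other is the fourth moment case of the noncommutative Khintchine inequality~\cite{LP}.

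\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Write $\Lambda(g)=\sum_vg(v)M_v$, where $v$ ranges over $\{0,1\}^n$. Let $k=\rank\Lambda(f)>0$. Passing to a submatrix, we may assume that all $M_v$ are $k\times k$ matrices and that $\Lambda(f)$ is invertible.

Let $\mathcal O$ be the closure of the set of tuples $(UM_vV)_v$ with $\det U=\det V=1$. Throughout $\mathcal O$, every matrix $\sum_v\omega^{Q(v)}M_v$ has rank at most $r$, and $\det\sum_vf(v)M_v$ keeps its nonzero value. In particular $0\notin\mathcal O$. Replace $(M_v)_v$ by a tuple in $\mathcal O$ that minimizes $\sum_v\tr(M_vM_v^*)$.

For every Hermitian $E$ of trace zero, the tuples $(e^{tE}M_v)_v$ with $t\in\mathbb R$ lie in $\mathcal O$. Differentiating at $t=0$ gives $\tr(E\sum_vM_vM_v^*)=0$, so $\sum_vM_vM_v^*$ is a scalar matrix. The same holds for $\sum_vM_v^*M_v$, which has the same trace. After rescaling,
\begin{equation}\label{eq:scaled}
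\sum_vM_vM_v^*=\sum_vM_v^*M_v=I.
\end{equation}

Choose $Q$ uniformly at random and put $\theta_v=\omega^{Q(v)}$. In any nonempty set of at most four points of $\{0,1\}^n$, some product of at most two literals takes the value $1$ on exactly one point. To find it, pass to the smaller side of a nonconstant coordinate, and repeat once if necessary. Removing that point and continuing gives a triangular evaluation matrix with ones on the diagonal. Hence any four of the $\theta_v$ are independent uniform $m$-th roots of unity.

Let $M=\sum_v\theta_vM_v$. Then $\mathbb E\tr(MM^*)=k$, and
\[
\mathbb E\tr\big((MM^*)^2\big)=\sum_{a,b,c,d}\mathbb E\big(\theta_a\bar\theta_b\theta_c\bar\theta_d\big)\tr(M_aM_b^*M_cM_d^*).
\]
The expectation vanishes if some index occurs only once. Let $\Sigma_0$, $\Sigma_1$, $\Sigma_2$, $\Sigma_3$ be the sums of the traces over the quadruples with
\[
a=b=c=d,\qquad a=b,\ c=d,\qquad a=d,\ b=c,\qquad a=c,\ b=d,
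\]
respectively. The fourth moment equals $\Sigma_1+\Sigma_2-\Sigma_0$ if $m>2$, and $\Sigma_1+\Sigma_2+\Sigma_3-2\Sigma_0$ if $m=2$. We have $\Sigma_0\geq0$, and \eqref{eq:scaled} gives $\Sigma_1=\Sigma_2=k$. By the Cauchy--Schwarz inequality and~\eqref{eq:scaled},
\[
|\Sigma_3|\leq\sum_{a,b}\tr(M_aM_b^*M_bM_a^*)=k .
\]
So the fourth moment is at most $3k$. Since $\rank M\leq r$, we have $(\tr MM^*)^2\leq r\tr((MM^*)^2)$. Taking expectations gives
\[
k^2\leq\mathbb E(\tr MM^*)^2\leq3rk.\qedhere
\]
\end{proof}

\section{Nilpotent algebras and groups}\label{sect:algebras}

In this section we transfer the lower bound to the algebraic models of~\cite{Kom} and~\cite{BST}. We fix distinct primes $p$ and $q$, and take $\ell$ from Theorem~\ref{thm:main} with $\varepsilon=1/2$.

As in~\cite{Kom}, we write a finite nilpotent algebra from a congruence modular variety as $\alg A=\alg L\otimes\alg U$. Here $\alg L$ is polynomially equivalent to a module, and the basic operations have the form
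\[
f^{\alg A}\big((l_1,u_1),\dots,(l_k,u_k)\big)=\big(f^{\alg L}(\bar l)+\hat f(\bar u),\ f^{\alg U}(\bar u)\big).
\]
Such algebras have a Mal'cev term. A Mal'cev algebra $\alg U$ is \emph{$2$-supernilpotent} if its ternary commutator is trivial~\cite{AM}. We use the following consequence~\cite{Opr}. There is a $7$-ary term such that, for every polynomial operation $f$ and all tuples $\bar a_i,\bar b_j,\bar c_k$, it computes $f(\bar a_1,\bar b_1,\bar c_1)$ from the other seven values $f(\bar a_i,\bar b_j,\bar c_k)$ with $i,j,k\in\{0,1\}$.

We say that a circuit over $\alg A$ \emph{recognizes} a Boolean function if each of its inputs is assigned an $A$-valued function of one input bit, and its output determines the value of the Boolean function.

\begin{cor}\label{cor:algebras}
Let $\alg A=\alg L\otimes\alg U$ be a finite nilpotent algebra with finitely many basic operations, where $\alg L$ has $p$-power order and $\alg U$ is $2$-supernilpotent. Then circuits over $\alg A$ that recognize $\SYS_{q,\ell,n}$ have size $2^{\Omega(n)}$.
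\end{cor}

\begin{proof}
Consider such a circuit with $k$ gates, counting its inputs. Fix a base point $(x_0,z_0,y_0)$. The $U$-component of a gate is a polynomial operation of $\alg U$ applied to the $U$-components of the inputs. Its value at $(x,z,y)$ is therefore determined by its values at the seven points obtained by replacing at least one of $x,z,y$ by the base value. Each of these depends on at most two of $x,z,y$. So all $U$-components are $O(1)$-simple.

The operations $f^{\alg L}$ are affine. By induction along the circuit, the $L$-component of the output is thus a constant plus one summand per gate. For an input, this summand is an endomorphic image of its $L$-component. For any other gate, it is an endomorphic image of $\hat f$ applied to the $U$-components of the gate's arguments. Each summand is $O(1)$-simple.

By Lemma~\ref{lem:pgroup}, every $\mathbb F_p$-valued function of the $L$-component of the output has cylinder rank $k^{O(1)}$. Summing over the possible $U$-components of the output gives $\crk(\SYS_{q,\ell,n})\leq k^{O(1)}$. The claim follows from Theorem~\ref{thm:main}.
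\end{proof}

For an example, let $\alg U$ be the Heisenberg group of order $q^3$, with generators $a,b$ and central element $c=[a,b]$. Each congruence in~\eqref{eq:system} is then an equation $\prod_i[a^{x_{ji}},b^{z_{ji}}]=c^{y_j}$ of constant size over $\alg U$. By Corollary~\ref{cor:algebras}, no fixed algebra $\alg L\otimes\alg U$ with $|L|$ a power of $p$ can express the conjunction of these $n$ equations in subexponential size.

Conjecture~\ref{conj:CDH} was introduced in~\cite{BST} to study programs over extensions of $p$-groups by nilpotent groups. A \emph{program} of length $k$ over a group $\Gamma$ is a product $w_1\cdots w_k$ in which each $w_i$ is a $\Gamma$-valued function of one input bit. It recognizes a Boolean function if the product determines the value of that function.

\begin{cor}
Let $\Gamma$ be a finite group with a normal $p$-subgroup $P$ such that $\Gamma/P$ is nilpotent of class at most two. Then programs over $\Gamma$ that recognize $\SYS_{q,\ell,n}$ have length $2^{\Omega(n)}$.
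\end{cor}

\begin{proof}
Let $\pi_i$ be the image of $w_1\cdots w_i$ in $\Gamma/P$. Sort its factors according to whether they depend on $x$, $z$ or $y$. Every exchange of two factors introduces a central commutator that depends on two of these three variables. Therefore
\[
\pi_i=u_1(x,z)\,u_2(x,y)\,u_3(z,y)
\]
for suitable maps into $\Gamma/P$, and $\pi_i$ is $|\Gamma/P|$-simple.

Choose a set-theoretic section $\sigma\colon\Gamma/P\to\Gamma$ with $\sigma(1)=1$, and put
\[
g_i=\sigma(\pi_{i-1})\,w_i\,\sigma(\pi_i)^{-1}\in P .
\]
The map $g_i$ is determined by $\pi_{i-1}$ and one input bit, so it is $2|\Gamma/P|$-simple. Moreover $w_1\cdots w_k=g_1\cdots g_k\,\sigma(\pi_k)$. Hence the recognized function has the form
\[
\sum_{\nu\in\Gamma/P}[\pi_k=\nu]\,\varphi_\nu(g_1\cdots g_k).
\]
By Lemma~\ref{lem:pgroup} its cylinder rank over $\mathbb F_p$ is $k^{O(1)}$, and Theorem~\ref{thm:main} applies.
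\end{proof}

\end{document}
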